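\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\MSD}{\mathrm{MSD}}
\newcommand{\dn}[1]{\|#1\|_\diamond}
\DeclareMathOperator{\tr}{tr}

\title{Improved Rounding and Optimal Hardness\\ for the Largest Simplex Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ points in $\Q^d$, we seek a largest $j$-dimensional simplex in their convex hull. A closely related problem is to find a largest $j\times j$ principal minor of a positive semidefinite matrix. The best known approximation ratio for the latter, due to Nikolov, is $j^j/j!\sim e^j/\sqrt{2\pi j}$. We give a deterministic polynomial time algorithm with ratio $\exp(j-j^{1/2-\epsilon})$ for any fixed $\epsilon>0$. We also prove that ratio $e^{(1-\epsilon)j}$ is $\NP$-hard to achieve, confirming Nikolov's conjecture that the base $e$ is optimal. Both results hold for simplices with the square roots of these ratios. Our analysis improves the Dvoretzky--Rogers volume bound by a superpolynomial factor, and shows that the $D$-optimal design relaxation has integrality gap $\exp(d-d^{1/2+o(1)})$.
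\end{abstract}

\section{Introduction}

An instance of the maximum volume $j$-simplex problem ($j$-MVS) is a list of points $v_1,\ldots,v_n\in\Q^d$. A solution is a $j$-dimensional simplex contained in their convex hull, and its volume is to be maximized. The problem goes back to Gritzmann, Klee, and Larman~\cite{GKL}.

Its algebraic counterpart is the maximum $j$-subdeterminant problem ($j$-MSD). Here the input is an $n\times n$ matrix $M\succeq0$ of rank $d\ge j$, and we look for a set attaining
\[
\MSD_j(M)=\max_{|S|=j}\det M_{S,S}.
\]
If $M$ is the Gram matrix of $v_1,\ldots,v_n$, this amounts to selecting $j$ vectors that span a parallelepiped of largest volume. The problem appears in low-rank approximation, discrepancy theory, and experimental design, and as the task of finding the mode of a fixed-size determinantal point process.

\subsection{Prior Work}

Khachiyan~\cite{Kha} and Packer~\cite{Pac} obtained approximation ratios of the form $j^{O(j)}$, and Di Summa, Eisenbrand, Faenza, and Moldenhauer~\cite{DEFM} obtained $(O(\log d))^d$ for $j=d$. Nikolov~\cite{Nik} approximated $j$-MSD within essentially $j^j/j!=e^{j-\Theta(\log j)}$ by rounding a convex relaxation. Later work has concentrated on more general constraints. Nikolov and Singh~\cite{NS} estimated the optimum under partition constraints within $e^{j+o(j)}$, and simply exponential approximations were recently found for partition matroids~\cite{BX,SV} and general matroids~\cite{BLSX}. For $j$-MSD itself, Nikolov's ratio has remained the best known.

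Koutis~\cite{Kou}, \c{C}ivril and Magdon-Ismail~\cite{CM}, and Di Summa et al.~\cite{DEFM} proved hardness of approximation within $c^j$ for some constant $c>1$. Nikolov conjectured that the correct constant for $j$-MSD is $e$.\footnote{The factor is printed in~\cite{Nik} as $e^{j-\epsilon}$. The algorithm of that paper already does better than this, so we read it as $e^{(1-\epsilon)j}$.}

For $j=d$, Nikolov's guarantee corresponds to a lemma of Dvoretzky and Rogers~\cite{DR}: if unit vectors satisfy $\sum c_iv_iv_i^T=I$ with $c_i\geq 0$, then some $d$ of them have squared determinant at least $d!/d^d$. Pe{\l}czy\'nski and Szarek~\cite{PS} (see also~\cite{FNZ}) improved this by a factor that depends on the number of vectors and is constant in the worst case. Random examples show that the exponential rate is sharp; see Zhang~\cite{Zha}. Such examples limit one relaxation, but do not imply computational hardness.

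\subsection{Our Contribution}

We improve Nikolov's ratio by a superpolynomial factor.

\begin{theorem}\label{thm:alg}
For every fixed $\epsilon\in(0,1/2)$, $j$-MSD can be approximated in deterministic polynomial time within a factor of $\exp(j-j^{1/2-\epsilon})$, and $j$-MVS within the square root of this factor.
\end{theorem}

The degree of the polynomial depends on $\epsilon$. Our second result rules out an exponential improvement.

\begin{theorem}\label{thm:hard}
For every fixed $\epsilon>0$ it is $\NP$-hard to distinguish the following cases, given unit vectors that span $\Q^d$:
\begin{itemize}
\item some $d$ of the vectors form an orthonormal basis;
\item every $d$ of the vectors have squared determinant at most $e^{-(1-\epsilon)d}$.
\end{itemize}
Consequently, for every $\epsilon>0$ it is $\NP$-hard to approximate $j$-MSD within $e^{(1-\epsilon)j}$, or $j$-MVS within $e^{(1/2-\epsilon)j}$, already for $j=d$.
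\end{theorem}

Unless $\mathsf P=\NP$, the optimal bases for the two problems are therefore exactly $e$ and $\sqrt e$. A cardinality constraint is a partition constraint, so the base in~\cite{NS} is optimal as well.

Our rounding theorem (Theorem~\ref{thm:full}) multiplies the Dvoretzky--Rogers bound by $\exp(d^{1/2-\epsilon})$. Section~\ref{sec:gap} shows that the exponent $1/2$ in that theorem cannot be increased.

\subsection{Techniques}

For $j=d$, Nikolov samples $d$ vectors according to a fractional solution. We sample $2d$ vectors and then choose half of them. The choice reduces to the following problem: given a symmetric orthogonal $m\times m$ matrix $A$, find $x\in[-1,1]^m$ for which $f(x)=\ln\det(I+\mathrm{diag}(x)A)$ is nearly $\sqrt m$.

The gradient of $f$ may vanish, so we also move along directions of positive curvature. Steps of this kind are used by Subag~\cite{Sub} for spin glasses, and in~\cite{BX,BLSX} for determinants. Curvature $m^{-1/2}$, sustained over a distance $\sqrt m$, yields the gain we want. The difficulty is that there may be no positive curvature at $0$, for instance when $A$ is a normalized Hadamard matrix. We show that a small random perturbation of $x$ creates curvature at almost no cost. We measure the Hessian in a norm that changes slowly with $x$, so that the curvature persists.

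The hardness proof starts from a set system in the style of Feige~\cite{Fei}. Either it has an exact cover, or no subfamily of the appropriate size covers much more than a $1/e$ fraction of the elements exactly once. This gap is due to Guruswami and Trevisan~\cite{GT}. We replace each element by many coordinates, and each set by a generic orthonormal basis of its coordinate subspace. The main step bounds the $d$-th root of any squared determinant by the fraction of uniquely covered elements, up to a small error.

\section{Preliminaries}

We write $[n]=\{1,\ldots,n\}$, $V_S$ for the submatrix of $V$ with columns in $S$, $D_x$ for the diagonal matrix with diagonal $x$, and $e_k$ for the $k$-th elementary symmetric polynomial. The operator, Frobenius, and Schatten $p$-norms of a matrix are $\|H\|$, $\|H\|_F$, and $\|H\|_{S_p}$. The sum and the maximum of the absolute values of its entries are $|H|_1$ and $|H|_\infty$. The entrywise product is $H\circ H'$, and $\langle H,H'\rangle=\tr(H^TH')$.

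As in~\cite{Nik}, we describe algorithms using exact roots and eigenvectors. The estimates that involve them have slack, and polynomially many bits of precision suffice.

\subsection{Simplices and Subdeterminants}\label{sec:simplex}

An $\alpha$-approximation for $j$-MSD gives a $\sqrt\alpha$-approximation for $j$-MVS~\cite[Section~2.1]{Nik}. In the other direction, let $\mu=\max_{|S|=d}|\det V_S|$, where $V$ has columns $v_1,\ldots,v_n\in\R^d$. The largest $d$-simplex in the convex hull of $0,v_1,\ldots,v_n$ has volume between $\mu/d!$ and $(d+1)\mu/d!$. Indeed, its vertices can be taken among the given points, and the upper bound follows by expanding the determinant formula for its volume along the row of ones. It therefore suffices to prove Theorems~\ref{thm:alg} and~\ref{thm:hard} for subdeterminants.

\subsection{The Convex Relaxation}

Let $X\succeq0$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_d$, and put $\lambda_0=\infty$. As shown in~\cite{Nik}, there is a unique $k\in\{0,\ldots,j-1\}$ for which $\nu=\frac1{j-k}\sum_{i>k}\lambda_i$ satisfies $\lambda_k>\nu\ge\lambda_{k+1}$.

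\begin{theorem}[{\cite[Sections 4 and 5]{Nik}}]\label{thm:nik}
Let $M$ be the Gram matrix of $v_1,\ldots,v_n\in\R^d$. In deterministic polynomial time one can find weights $c_i\ge0$ with $\sum c_i=j$, and a set $S_0$ of size $j$, such that for $X=\sum c_iv_iv_i^T$,
\[
\lambda_1\cdots\lambda_k\,\nu^{j-k}\ge\tfrac12\MSD_j(M)
\qquad\text{and}\qquad
\det M_{S_0,S_0}\ge\frac{j!}{j^j}\,e_j(\lambda).
\]
\end{theorem}

\subsection{Probabilistic Tools}

For fixed $q$, one can construct in polynomial time a multiset $\Omega$ of vectors in $\{\pm1\}^m$ whose uniformly random element $\xi$ has $2q$-wise independent unbiased coordinates~\cite{ABI}. For symmetric matrices $H_1,\ldots,H_m$, the noncommutative Khintchine inequality~\cite{LP} states that
\begin{equation}\label{eq:khin}
\E\tr\Bigl(\sum_k\xi_kH_k\Bigr)^{2q}\le C_q\tr\Bigl(\sum_kH_k^2\Bigr)^q .
\end{equation}
Only moments of degree $2q$ appear, so this holds for $\xi$ drawn from $\Omega$. We also use it for scalars.

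If a sum of independent Bernoulli variables has an integer mean, then the mean is a most likely value~\cite{Dar}.

Finally, let $F$ be a function of several independent Haar distributed matrices in $SO(m)$, $m\ge3$, that is $L$-Lipschitz for the $\ell_2$-sum of the Frobenius distances. Then, for an absolute constant $c>0$ \cite[Theorem~5.17]{Mec},
\begin{equation}\label{eq:conc}
\Pr[\,|F-\E F|\ge u\,]\le2\exp(-cmu^2/L^2).
\end{equation}

\subsection{Label Cover}

A Label Cover instance consists of a biregular bipartite graph with sides $\mathcal X,\mathcal Y$, label sets $\mathcal A,\mathcal B$ for the two sides, and a map $\pi_e:\mathcal A\to\mathcal B$ for each edge. A labeling satisfies $e=(x,y)$ if $\pi_e$ sends the label of $x$ to the label of $y$.

\begin{theorem}[\cite{ALMSS,Raz,Fei}]\label{thm:lc}
For every $\eta>0$ it is $\NP$-hard to distinguish instances in which some labeling satisfies all edges from instances in which every labeling satisfies at most an $\eta$ fraction. This holds with degrees and label sets depending only on $\eta$.
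\end{theorem}

\section{The Full-Dimensional Case}

Throughout this section $\epsilon\in(0,1/2)$ is fixed and $m$ is large in terms of $\epsilon$. The positive constants $c,C$, and those in $O(\cdot)$, depend only on $\epsilon$ and may change from line to line.

Let $A$ be a symmetric orthogonal $m\times m$ matrix. On the cube $Q=[-\frac12,\frac12]^m$ define
\[
f(x)=\ln\det(I+D_xA),\quad B(x)=(A+D_x)^{-1},\quad g_i(x)=B(x)_{ii},\quad K(x)=B(x)\circ B(x).
\]
Since $I+D_xA=(A+D_x)A$, the gradient of $f$ is $g$ and its Hessian is $-K$. Adding $u$ to $x_i$ changes $f$ by exactly $\ln(1+ug_i(x))$. We have $f(0)=0$, $|f|\le m$, and $\|B\|\le2$. Thus $K$ has nonnegative entries and row sums at most $4$, and $\|K\|\le4$. The identity $B(x)-B(y)=B(x)D_{y-x}B(y)$ gives $\|B(x)-B(y)\|_F\le4\|x-y\|_2$, and hence
\begin{equation}\label{eq:lip}
\|K(x)-K(y)\|\le16\|x-y\|_2,\qquad |K(x)-K(y)|_1\le16\sqrt m\,\|x-y\|_2 .
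\end{equation}

\subsection{Local Search}

We measure the Hessian in the norm
\[
\dn H=\max\{\langle\Sigma,H\rangle:\ |\Sigma|_\infty\le1,\ \|\Sigma\|\le\sqrt m\}.
\]
It satisfies $\dn H\le|H|_1$ and $\dn H\le\sqrt m\,\|H\|_{S_1}$.

\begin{lemma}\label{lm:search}
Given $y\in[-\frac18,\frac18]^m$ and $\rho\in[\frac1m,1]$, one can compute in polynomial time a point $y^*\in Q$ with $f(y^*)\ge f(y)$. If $\dn{K(y)}\ge\rho m$, then moreover $f(y^*)\ge f(y)+c\rho^3\sqrt m$.
\end{lemma}
\begin{proof}
Let $\lambda=\rho/(10\sqrt m)$, $\sigma=\lambda/100$, and $h(x)=f(x)-\frac\lambda8\|x-y\|_2^2$. Start at $x=y$. With $F=\{i:|x_i|\le\frac14\}$ for the current $x$, make the following moves while one of them applies.
\begin{enumerate}
\item Suppose $|g_i(x)|>\lambda$ for some $i\in F$. Then $|\partial_ih|\ge3\lambda/4$, and the Hessian of $h$ has norm at most $5$. Change $x_i$ by $\pm\sigma$ so that $h$ increases by at least $\lambda\sigma/2$.
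\item Suppose $K(x)_{F,F}$ has a unit eigenvector $u$ with eigenvalue below $-\lambda$. By~\eqref{eq:lip}, the second derivative of $h$ in direction $u$ is at least $\lambda-16\sigma-\lambda/4\ge\lambda/2$ on the segment with endpoints $x\pm\sigma u$. Move to the better endpoint, increasing $h$ by at least $\lambda\sigma^2/4$.
\end{enumerate}
The point stays in $Q$, so the process stops after $O(m/\lambda^3)$ moves. Its final point $x=y^*$ satisfies $f(x)\ge f(y)+\frac\lambda8\|x-y\|_2^2$.

At this point $K(x)_{F,F}$ has trace at most $\lambda^2m\le\lambda m$ and no eigenvalue below $-\lambda$. Its $S_1$-norm is therefore at most $3\lambda m$. Each $i\notin F$ has $|x_i-y_i|\ge\frac18$, so there are at most $8\sqrt m\|x-y\|_2$ such indices. The entries of $K(x)$ in their rows and columns sum to at most $64\sqrt m\|x-y\|_2$. Together with~\eqref{eq:lip}, this gives
\[
\dn{K(y)}\le3\lambda m^{3/2}+80\sqrt m\,\|x-y\|_2=0.3\rho m+80\sqrt m\,\|x-y\|_2 .
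\]
If the left side is at least $\rho m$, then $\|x-y\|_2\ge\rho\sqrt m/120$, and the claim follows.
\end{proof}

\subsection{Random Starting Points}

The next lemma shows that any loss from a random perturbation can be recovered by a gradient step.

\begin{lemma}\label{lm:noloss}
If $y$ has independent mean zero coordinates in $[-\frac1{40},\frac1{40}]$, then $\E[f(y)+\frac1{32}\|g(y)\|_2^2]\ge0$.
\end{lemma}
\begin{proof}
Define successively $w_i=g_i(z_1,\ldots,z_{i-1},0,\ldots,0)$ and $z_i=y_i+w_i/16$. Then $|w_i|\le2$ and $|z_i|\le0.15$. Since $\ln(1+u)\ge u-u^2$ for $|u|\le\frac12$,
\[
f(z)=\sum_i\ln(1+z_iw_i)\ge\sum_iy_iw_i+0.04\|w\|_2^2 .
\]
On the other hand, Taylor's theorem and $\|K\|\le4$ give
\[
f(z)\le f(y)+\tfrac1{16}\langle g(y),w\rangle+\tfrac1{128}\|w\|_2^2
\le f(y)+\tfrac1{32}\|g(y)\|_2^2+\tfrac5{128}\|w\|_2^2 .
\]
Now $\frac5{128}<0.04$, and $\E\, y_iw_i=0$ because $w_i$ depends only on $y_1,\ldots,y_{i-1}$.
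\end{proof}

We use a family of perturbations of polynomial size. Set
\[
\gamma=\epsilon/10,\quad J=\lceil2/\gamma\rceil,\quad R=2J+2,\quad
\delta=\frac{\gamma}{10\cdot4^J},\quad q=\lceil20/\delta\rceil,\quad t=m^{-\delta}.
\]
Thus $t^q\le m^{-20}$, while $t^{10r}\ge m^{-\gamma}$ for all $r\le4^J$. Let $\Omega$ be a $2q$-wise independent space of sign vectors. A \emph{starting point} is a vector
\[
y=t\sum_{s=1}^Ra_s\xi_s,\qquad a\in\{0,\ldots,q\}^R,\quad\xi_1,\ldots,\xi_R\in\Omega .
\]
It satisfies $\|y\|_\infty=O(t)$. We write $y(a)$ for the random starting point in which $a$ is fixed and the $\xi_s$ are independent and uniform in $\Omega$.

Truncating the series $f(y)=-\sum_{i\ge1}\tr(-D_yA)^i/i$ and $B(y)=\sum_{i\ge0}A(-D_yA)^i$ after degree $q$ approximates $f(y)+\frac1{32}\|g(y)\|_2^2$ within $O(mt^q)$ by a polynomial of degree at most $2q$. This polynomial has the same mean as it would under fully independent signs. So Lemma~\ref{lm:noloss} gives, for every $a$,
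\begin{equation}\label{eq:noloss}
\E\bigl[f(y(a))+\tfrac1{32}\|g(y(a))\|_2^2\bigr]\ge-1 .
\end{equation}

\subsection{Creating Curvature}

The matrix $K(0)=A\circ A$ is doubly stochastic. For $U\subseteq[m]$, let $K_U$ be $K(0)$ with all entries outside $U\times U$ replaced by zero. We first find a time at which the corresponding random walk has nearly stopped spreading.

\begin{lemma}\label{lm:scale}
There are $U\subseteq[m]$, $r\in\{4,4^2,\ldots,4^J\}$, and $\theta\ge c/\sqrt m$ such that
\[
\|K_U\|\ge\tfrac12,\qquad|K_U^r|_\infty\le\theta^2,\qquad\tr K_U^{4r}\ge m^{1-\gamma}\theta^2 .
\]
\end{lemma}
\begin{proof}
Start with $U_1=[m]$ and define
\[
P_s=K_{U_s}^{4^s},\qquad\tau_s=\tr P_s,\qquad U_{s+1}=\{i\in U_s:(P_s)_{ii}\le4J\tau_s/m\}.
\]
Each step removes at most $m/(4J)$ indices. For $s\le J+1$, the entries of $K_{U_s}$ therefore sum to at least $m/2$. Hence $\frac12\le\|K_{U_s}\|\le1$ and $c\le\tau_s\le m$. It follows that some $s\le J$ has
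\[
\tau_{s+1}/\tau_s\ge(c/m)^{1/J}\ge4Jm^{-\gamma}.
\]
Take $U=U_{s+1}$, $r=4^s$, and $\theta^2=4J\tau_s/m$. The trace bound is the last display. For the entry bound, note that $0\le K_U^r\le P_s$ entrywise, and that $P_s$ is positive semidefinite with diagonal at most $\theta^2$ on $U$.
\end{proof}

The following lemma is the main step in the analysis.

\begin{lemma}\label{lm:curv}
There is an $a\in\{0,\ldots,q\}^R$ with $\E\dn{K(y(a))}\ge m^{1-2\gamma}$.
\end{lemma}
\begin{proof}
Take $U,r,\theta$ from Lemma~\ref{lm:scale}. Suppose first that $\theta\ge m^{-1/4}$, and let $\Sigma=\theta^{-2}K_U^{4r-1}$. The row sums of $K_U$ are at most $1$, so $|\Sigma|_\infty\le1$ and $\|\Sigma\|\le\sqrt m$. Since $\langle\Sigma,K(0)\rangle=\theta^{-2}\tr K_U^{4r}\ge m^{1-\gamma}$, we can take $a=0$. Assume from now on that $\theta<m^{-1/4}$.

\medskip\noindent\emph{Step 1: finite differences.}
Choose constants $\alpha_0,\ldots,\alpha_q$ such that $\sum_b\alpha_bp(b)=p'(0)$ for every polynomial $p$ of degree at most $q$. Let $y$ be a starting point, $B=B(y)$, and let $\xi,\xi'$ be sign vectors. Put $E=BD_\xi B$, $E'=BD_{\xi'}B$, and $G=BD_\xi BD_{\xi'}B$. Truncating $B(y+x)=\sum_iB(-D_xB)^i$, and its entrywise square, after degree $q$ gives
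\begin{align}
E&=-t^{-1}\sum_b\alpha_bB(y+bt\xi)+O(m^{-19}),\label{eq:d1}\\
H:=2E\circ E'+2B\circ(G+G^T)&=t^{-2}\sum_{b,b'}\alpha_b\alpha_{b'}K(y+bt\xi+b't\xi')+O(m^{-19}),\label{eq:d2}
\end{align}
where the errors are entrywise. Here $H$ is the coefficient of $uu'$ in $K(y+u\xi+u'\xi')$.

\medskip\noindent\emph{Step 2: a contraction with small entries that correlates with $B$.}
Write $r=2^\ell$, so that $\ell\le R-2$. Let $L_0$ be $A$ with all entries outside $U\times U$ replaced by zero, and let $y_0=0$. We choose $a_1,\ldots,a_\ell$ in turn, and define
\[
L_s=L_{s-1}D_{\xi_s}L_{s-1},\qquad y_s=y_{s-1}+a_st\xi_s,\qquad Z_s=L_s\circ B(y_s).
\]
These matrices are symmetric, $\|L_s\|\le1$, and $Z_0=K_U$. Averaging over $\xi_s$ alone, entry by entry, gives
\[
\E_{\xi_s}\bigl[L_s\circ\bigl(B(y_{s-1})D_{\xi_s}B(y_{s-1})\bigr)\bigr]=Z_{s-1}^2 .
\]
Let $p_s=4r/2^s$ and $\mu_s=\E\|Z_s\|_{S_{p_s}}$, with $a_s$ chosen to maximize $\mu_s$. Substitute~\eqref{eq:d1} in the last identity and take $S_{p_s}$-norms. Since $\|Z_{s-1}^2\|_{S_{p_s}}=\|Z_{s-1}\|_{S_{p_{s-1}}}^2$, Jensen's inequality yields
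\[
\mu_{s-1}^2\le Ct^{-1}\mu_s+O(m^{-18}).
\]
By induction $\mu_s\ge ct^{2^s-1}\mu_0^{2^s}$; the error terms are negligible because $\mu_0\ge\frac12$ and $t^r\ge m^{-\gamma}$. As $p_\ell=4$, we obtain
\begin{equation}\label{eq:Z}
\E\tr Z_\ell^4\ge\mu_\ell^4\ge ct^{4r}\tr K_U^{4r}\ge ct^{4r}m^{1-\gamma}\theta^2 .
\end{equation}

Call an event \emph{likely} if it has probability $1-O(m^{-18})$. By the scalar case of~\eqref{eq:khin}, the square of a linear form in $\xi_s$ exceeds $t^{-1}$ times its variance with probability $O(t^q)$. So it is likely that $L_s\circ L_s\le t^{-1}(L_{s-1}\circ L_{s-1})^2$ entrywise for all $s\le\ell$. In that case $L_\ell\circ L_\ell\le t^{-r}K_U^r$, and therefore
\begin{equation}\label{eq:flat}
|L_\ell|_\infty\le\omega:=t^{-r/2}\theta .
\end{equation}
Note that $m^{-1/2}\le\omega\le m^{-1/5}$.

\medskip\noindent\emph{Step 3: the test matrix.}
Condition on $\xi_1,\ldots,\xi_\ell$ satisfying~\eqref{eq:flat}. Write $L=L_\ell$ and $Z=Z_\ell$, and use the notation of Step~1 with $y=y_\ell$, $\xi=\xi_{\ell+1}$, and $\xi'=\xi_{\ell+2}$. Let
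\[
W=LD_\xi L,\qquad W'=LD_{\xi'}L,\qquad\Sigma=W\circ W'.
\]
The entries of $W$ and $W'$ have variance at most $\omega^2$, so it is likely that $|\Sigma|_\infty\le\omega^2/t$.

Next, $\Sigma=\sum_k\xi(k)H_k$, where $\xi(k)$ is the $k$-th coordinate of $\xi$ and $(H_k)_{ii'}=L_{ik}W'_{ii'}L_{i'k}$. For any vector $z$, using $|L|_\infty\le\omega$, $\|L\|\le1$, and $\|W'\|\le1$ in this order,
\[
\sum_k\|H_kz\|_2^2\le\omega^2\sum_{i,k}\Bigl(\sum_{i'}L_{ki'}W'_{ii'}z_{i'}\Bigr)^2
\le\omega^2\sum_{i,i'}(W'_{ii'})^2z_{i'}^2\le\omega^2\|z\|_2^2 .
\]
By~\eqref{eq:khin}, applied conditionally on $\xi'$, we have $\E\tr\Sigma^{2q}\le Cm\omega^{2q}$. So it is likely that $\|\Sigma\|\le\omega/t$. When both bounds hold, $t\omega^{-2}\Sigma$ has entries at most $1$ in absolute value and norm at most $1/\omega\le\sqrt m$, and thus
\begin{equation}\label{eq:test}
\dn H\ge t\omega^{-2}\langle\Sigma,H\rangle .
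\end{equation}

\medskip\noindent\emph{Step 4: the correlation.}
With expectations over $\xi$ and $\xi'$, we have $\E[W\circ E]=\E[W'\circ E']=Z^2$. By independence, $\E\langle\Sigma,E\circ E'\rangle=\tr Z^4$. For the other part of $H$, let $T_{ii'}=\sum_kB_{ik}^2L_{i'k}^2$. Then
\[
|\E\,\Sigma_{ii'}G_{ii'}|
=\Bigl|\sum_{k,k'}(B_{ik}L_{ik}L_{i'k})\,B_{kk'}\,(B_{i'k'}L_{ik'}L_{i'k'})\Bigr|
\le2\omega^2\sqrt{T_{ii'}T_{i'i}}\le\omega^2(T_{ii'}+T_{i'i}).
\]
Since $|T|_\infty\le4\omega^2$ and $|T|_1\le4m$, we have $\|T\|_F\le4\omega\sqrt m$. Also $\|B\|_F\le2\sqrt m$. By Cauchy--Schwarz, $|\E\langle\Sigma,B\circ G\rangle|\le16\omega^3m$, and the same holds for $G^T$. Hence
\[
\E\langle\Sigma,H\rangle\ge2\tr Z^4-64\omega^3m .
\]

Now remove the conditioning. Both $t\omega^{-2}|\langle\Sigma,H\rangle|$ and $t\omega^{-2}\tr Z^4$ are always $O(m^3)$, so the failure of a likely event contributes $o(1)$ to their expectations. From~\eqref{eq:Z} and~\eqref{eq:test},
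\[
\E\dn H\ge t\bigl(ct^{5r}m^{1-\gamma}-64\omega m\bigr)-o(1)\ge ct^{5r+1}m^{1-\gamma},
\]
because $t^{5r}m^{1-\gamma}\ge m^{0.9}$ and $\omega m\le m^{0.8}$. By~\eqref{eq:d2} and the triangle inequality, some $b,b'$ satisfy
\[
\E\dn{K(y_\ell+bt\xi+b't\xi')}\ge ct^{5r+3}m^{1-\gamma}\ge m^{1-2\gamma}.
\]
Take $a_{\ell+1}=b$, $a_{\ell+2}=b'$, and set any remaining $a_s$ to zero.
\end{proof}

\subsection{The Rounding Algorithm}

Algorithm~\ref{alg:sign} tries every starting point. It does not need to know the objects constructed in Lemmas~\ref{lm:scale} and~\ref{lm:curv}.

\begin{algorithm}[ht]
\caption{Signing a Symmetric Orthogonal Matrix}\label{alg:sign}
\begin{algorithmic}
\REQUIRE Symmetric orthogonal $m\times m$ matrix $A$.
\FOR{every starting point $y$}
\STATE Compute $y^+=y+g(y)/8$;
\STATE Compute the point $y^*$ of Lemma~\ref{lm:search} with $\rho=\frac12m^{-2\gamma}$;
\ENDFOR
\STATE Let $x$ maximize $f$ among all the points $y^+$ and $y^*$;
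\FOR{$i=1,\ldots,m$}
\STATE Replace $x_i$ by the sign that makes $\det(I+D_xA)$ larger;
\ENDFOR
\ENSURE $x$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:sign}
Algorithm~\ref{alg:sign} runs in deterministic polynomial time. For large $m$, its output $x\in\{\pm1\}^m$ satisfies $\det(I+D_xA)\ge\exp(m^{1/2-\epsilon})$.
\end{theorem}
\begin{proof}
There are at most $((q+1)|\Omega|)^R$ starting points, which is polynomial in $m$. Let $y=y(a)$, with $a$ from Lemma~\ref{lm:curv}. The variable $\dn{K(y)}$ is at most $4m$ and has mean at least $2\rho m$, so it is at least $\rho m$ with probability at least $\rho/4$. Lemma~\ref{lm:search} then gives $\E f(y^*)\ge\E f(y)+c\rho^4\sqrt m$.

The point $y^+$ lies in $Q$, and $\|K\|\le4$ implies $f(y^+)\ge f(y)+\frac1{16}\|g(y)\|_2^2$. Adding the two estimates and using~\eqref{eq:noloss},
\[
\E[f(y^*)+f(y^+)]\ge cm^{1/2-8\gamma}-2\ge2m^{1/2-\epsilon}.
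\]
So the selected point has $f(x)\ge m^{1/2-\epsilon}$. The determinant is affine in each $x_i$, so the final loop does not decrease it.
\end{proof}

\begin{theorem}\label{thm:full}
Fix $\epsilon\in(0,1/2)$ and let $d$ be large enough. Given a matrix $V$ with columns $v_1,\ldots,v_n\in\R^d$, $n\ge d$, and a probability vector $p$, one can find in deterministic polynomial time a set $S$ of size $d$ with
\[
\det(V_S)^2\ge\exp(d^{1/2-\epsilon})\;d!\,\det\Bigl(\sum_ip_iv_iv_i^T\Bigr).
\]
\end{theorem}
\begin{proof}
We may assume that $X=\sum p_iv_iv_i^T$ is nonsingular. Let $w_1,w_2,\ldots$ be independent, each equal to $v_i$ with probability $p_i$. For any matrix $Y$,
\[
\E\det\Bigl(Y+\sum_{i=1}^kw_iw_i^T\Bigr)=(1+\partial_z)^k\det(Y+zX)\big|_{z=0}.
\]
For $k=1$ this is the rank-one update formula, and the general case follows by induction. The right side is computable in polynomial time, and it equals $\binom{2d}dd!\det X$ for $Y=0$ and $k=2d$. The method of conditional expectations therefore finds a $d\times2d$ matrix $W$, whose columns are input vectors, with
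\[
\det(WW^T)\ge\binom{2d}d\,d!\det X\ge\frac{4^d}{2d+1}\,d!\det X .
\]

Let $O_1=W^T(WW^T)^{-1/2}$, and complete it to an orthogonal matrix $O=(O_1\ O_2)$. The matrix $A=2O_1O_1^T-I$ is symmetric and orthogonal. Apply Theorem~\ref{thm:sign} to it, and let $T=\{i:x_i=1\}$. The rows of $\frac12(I+D_xA)O$ indexed by $T$ are those of $(O_1\ 0)$, and the other rows are those of $(0\ O_2)$. This matrix is nonsingular, so $|T|=d$. Complementary minors of an orthogonal matrix agree up to sign, and hence
\[
4^{-d}\det(I+D_xA)=\det\bigl((O_1)_{T,[d]}\bigr)^2=\frac{\det(W_T)^2}{\det(WW^T)} .
\]
Thus $\det(W_T)^2\ge\frac1{2d+1}\exp((2d)^{1/2-\epsilon})\,d!\det X$, which suffices for large $d$. The columns of $W_T$ are linearly independent, so they are $d$ distinct input vectors.
\end{proof}

\section{The General Case}

For general $j$ we look at the spectrum of the fractional solution. If it has substantial mass beyond its top $j$ eigenvalues, Nikolov's rounding already exceeds its stated guarantee. Otherwise we project to a full-dimensional instance.

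\begin{proof}[Proof of Theorem~\ref{thm:alg}]
It suffices to achieve ratio $\exp(j-j^{1/2-3\epsilon})$ for each $\epsilon\in(0,1/6)$. Bounded $j$ can be handled exactly by enumeration, so let $j$ be large. Write $M=V^TV$, apply Theorem~\ref{thm:nik}, and rescale $M$ so that $\nu=1$. Put
\[
\Lambda=\lambda_1\cdots\lambda_k\ge\tfrac12\MSD_j(M),\qquad
s=\sum_{i>j}\lambda_i=\sum_{i=k+1}^j(1-\lambda_i).
\]
As $j!/j^j\ge e^{-j}$, it is enough to find $S$ with $\det M_{S,S}\ge2\exp(j^{1/2-3\epsilon})\frac{j!}{j^j}\Lambda$.

Suppose first that $s\ge j^{1/2-2\epsilon}$. Let $T$ contain each $i>k$ independently with probability $\lambda_i\le1$. The mean of $|T|$ is the integer $j-k$, which is therefore a most likely value. By Markov's inequality $\Pr[|T|<2j]\ge\frac12$, so $\Pr[|T|=j-k]\ge\frac1{4j}$. Any $T$ of size $j-k$ has $\prod_{i>k,\,i\notin T}(1-\lambda_i)\le e^{-s}$. Hence
\[
e_j(\lambda)\ge\Lambda\,e_{j-k}(\lambda_{k+1},\ldots,\lambda_d)\ge\Lambda\,e^s/(4j),
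\]
and the set $S_0$ of Theorem~\ref{thm:nik} suffices.

Now suppose that $s<j^{1/2-2\epsilon}$. Let $j'$ be the number of $i\le j$ with $\lambda_i\ge\frac12$. Then $j'\ge k$ and $j-j'\le2s$. Since $\ln u\ge-2(1-u)$ on $[\frac12,1]$, we have $\lambda_1\cdots\lambda_{j'}\ge e^{-2s}\Lambda$. Project the $v_i$ onto the span of the top $j'$ eigenvectors of $X$, and apply Theorem~\ref{thm:full} there with $p_i=c_i/j$. Projection does not increase volume, so we obtain a set $S'$ of size $j'$ with
\[
\det M_{S',S'}\ge\exp\bigl((j')^{1/2-\epsilon}-2s\bigr)\,j'!\,j^{-j'}\Lambda .
\]

Extend $S'$ to a set $S$ of size $j$ by repeatedly adding a vector farthest from the current span $F$. While $\dim F<j$,
\[
\sum_ic_i\,\mathrm{dist}(v_i,F)^2\ge\sum_{i\ge j}\lambda_i=(j-k)-\sum_{i=k+1}^{j-1}\lambda_i\ge1,
\]
because the left side is the trace of the compression of $X$ to $F^\perp$. So each addition multiplies the determinant by at least $1/j$. Using $j'!\ge j!\,j^{-2s}$, we get
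\[
\det M_{S,S}\ge\exp\bigl((j')^{1/2-\epsilon}-2s-2s\ln j\bigr)\frac{j!}{j^j}\Lambda ,
\]
which suffices for large $j$.
\end{proof}

\section{Hardness of Approximation}

This section is independent of the previous two, and its notation is local.

\subsection{Unique Coverage}

For sets $T_1,\ldots,T_h\subseteq[N]$ and $\theta\in[0,1]^h$, choose each $T_g$ independently with probability $\theta_g$. Let $u_p(\theta)$ be the probability that $p\in[N]$ lies in exactly one chosen set. We need a version of the gap in~\cite{GT} with bounded set sizes and frequencies, and include a proof based on the partition systems of~\cite{Fei}.

\begin{lemma}\label{lm:cover}
For every $\beta>0$ there are constants $b,\Delta$ with the following property. Given sets $T_1,\ldots,T_h\subseteq[N]$ of size $b$, with each element in at most $\Delta$ of them, it is $\NP$-hard to distinguish between:
\begin{itemize}
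\item[] {\sc Yes:} some of the sets partition $[N]$;
\item[] {\sc No:} every $\theta\in[0,1]^h$ with $b\sum_g\theta_g\le N$ has $\frac1N\sum_pu_p(\theta)\le\frac1e+\beta$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $k\geq 2$ and then $\eta>0$ so that $(1-1/k)^{k-1}+1/k+k^6\eta\le1/e+\beta$. Take an instance from Theorem~\ref{thm:lc}, with degrees $D_{\mathcal X}$ and $D_{\mathcal Y}$. The elements are the tuples $(y,e_1,\ldots,e_k,z)$, where $y\in\mathcal Y$, each $e_i=(x_i,y)$ is an edge at $y$, and $z:\mathcal B\to[k]$. For $i\in[k]$, $x\in\mathcal X$, and $a\in\mathcal A$, let $T_{i,x,a}$ consist of the tuples with $x_i=x$ and $z(\pi_{e_i}(a))=i$. Then
\[
b=D_{\mathcal X}D_{\mathcal Y}^{k-1}k^{|\mathcal B|-1},\qquad\Delta=k|\mathcal A|,\qquad N=k|\mathcal X|b .
\]
If a labeling $\ell$ satisfies all edges, the sets $T_{i,x,\ell(x)}$ form a partition. Indeed, a tuple lies only in the one with $i=z(\ell(y))$ and $x=x_i$.

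Suppose instead that no labeling satisfies more than an $\eta$ fraction of the edges. Choose sets according to $\theta$, and independently choose a uniformly random tuple. Let $w_{i,x}=\sum_a\theta_{i,x,a}$. Each $x_i$ is uniform in $\mathcal X$, so $\E\sum_iw_{i,x_i}\le k$. With probability at least $1-1/k$ the tuple is \emph{light}, meaning that $w_{i,x_i}\le k^2$ for all $i$.

A \emph{collision} is a pair of chosen sets $T_{i,x_i,a}$ and $T_{i',x_{i'},a'}$ with $i\ne i'$ and $\pi_{e_i}(a)=\pi_{e_{i'}}(a')$. Fix $i\ne i'$ and consider the following random labeling. Each $x$ receives label $a$ with probability proportional to $\theta_{i,x,a}$. Each $y$ picks a random edge $e'=(x',y)$ and receives $\pi_{e'}(a')$, where $a'$ is drawn with probability proportional to $\theta_{i',x',a'}$. Labels are arbitrary when the weights vanish. This labeling satisfies at most an $\eta$ fraction of the edges. By a union bound over $a,a'$, the probability that the tuple is light and has a collision at $i,i'$ is at most $k^4\eta$. Over all pairs it is at most $k^6\eta$.

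Lightness and collisions do not depend on $z$. Fix everything except $z$, and suppose there is no collision. The chosen sets $T_{i,x_i,a}$ give some number $v$ of distinct labels $\pi_{e_i}(a)$, each associated with a single $i$. The tuple is covered exactly once only if $z$ sends exactly one of these labels to its $i$. This has probability $\frac vk(1-1/k)^{v-1}\le(1-1/k)^{k-1}$. Adding the three probabilities proves the lemma.
\end{proof}

\subsection{Random Subspaces}

For an integer $q$, let $m=bq$ and $d=Nq$. Index the coordinates of $\R^d$ by $[N]\times[q]$, and let $E_g$ be the $m$-dimensional coordinate subspace indexed by $T_g\times[q]$. The next lemma connects determinants to unique coverage. Its first step, an expansion in minors, is standard in finite free probability~\cite{MSS}.

\begin{lemma}\label{lm:random}
Consider a {\sc No} instance, and integers $0\le s_g\le m$ with $\sum_gs_g=d$. Let $\tilde P_g$ be the orthogonal projection onto a uniformly random $s_g$-dimensional subspace of $E_g$, chosen independently for each $g$. Then
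\[
\E\det\Bigl(\beta^2I+\sum_g\tilde P_g\Bigr)\le(m+1)^{2h}(1+\beta)^d\Bigl(\frac1e+2\beta\Bigr)^d .
\]
\end{lemma}
\begin{proof}
The determinant of a sum of matrices is a signed sum of products of minors, one from each summand, whose row sets and whose column sets both partition the coordinates. The law of $\tilde P_g$ is invariant under conjugation by diagonal sign matrices, so its non-principal minors have mean zero. Its principal minors of order $r$ sum to $\binom{s_g}r$. By symmetry, each one inside $T_g\times[q]$ has mean $\binom{s_g}r/\binom mr$. The expectation therefore equals
\[
\sum_{(R_0,\ldots,R_h)}\beta^{2|R_0|}\prod_{g=1}^h\binom{s_g}{r_g}\Big/\binom m{r_g},\qquad r_g=|R_g|,
\]
where the sum is over ordered partitions of $[N]\times[q]$ with $R_g\subseteq T_g\times[q]$ for $g\ge1$.

Fix the sizes $r_1,\ldots,r_h$, for which there are at most $(m+1)^h$ choices. Put $\theta_g=r_g/m$, so that $b\sum\theta_g\le N$. We use the binomial estimates
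\[
\binom{s_g}{r_g}\le(1+\beta)^{s_g}\beta^{r_g-s_g},\qquad
\binom m{r_g}^{-1}\le(m+1)\,\theta_g^{r_g}(1-\theta_g)^{m-r_g}.
\]
Since $\sum_g(s_g-r_g)=|R_0|$, each term with these sizes is at most $(1+\beta)^d(m+1)^h$ times
\[
\beta^{|R_0|}\prod_g\theta_g^{|R_g|}(1-\theta_g)^{m-|R_g|}.
\]

This expression factors over the coordinates. A coordinate $(p,i)\in R_g$ contributes the probability that $T_g$ is the only chosen set containing $p$. A coordinate in $R_0$ contributes at most $\beta$. Keeping $\theta$ fixed and summing over all partitions, regardless of their sizes, gives at most
\[
\prod_{p=1}^N(u_p(\theta)+\beta)^q\le\Bigl(\frac1e+2\beta\Bigr)^d
\]
by the AM--GM inequality. Summing over the choices of sizes completes the proof.
\end{proof}

\subsection{Derandomizing the Reduction}

We next find a constant number of bases in which every subset behaves like a random subspace. View $m\times m$ matrices as $b\times b$ arrays of $q\times q$ blocks. For $O=(O_1,\ldots,O_\chi)\in SO(m)^\chi$ and $S=(S_1,\ldots,S_\chi)$ with $S_c\subseteq[m]$, let $\Pi_c$ be the projection onto the span of the columns $S_c$ of $O_c$. A \emph{word} $w$ is a sequence of triples $(c,a,a')\in[\chi]\times[b]^2$, each naming block $(a,a')$ of $\Pi_c$. Let $\tau_{w,S}(O)$ be the trace of the product of the named blocks.

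\begin{lemma}\label{lm:gadget}
Fix $b,\chi,R$ and $\zeta>0$. For all large $q$ there is an $O\in SO(m)^\chi$ with rational entries such that
\[
|\tau_{w,S}(O)-\E\,\tau_{w,S}(\tilde O)|<\zeta q
\]
for all $S$ and all words $w$ of length at most $R$. Here $\tilde O$ is Haar distributed in $SO(m)^\chi$.
\end{lemma}
\begin{proof}
The map $O_c\mapsto\Pi_c$ is $2$-Lipschitz in the Frobenius norm, and all blocks have operator norm at most $1$. So $\tau_{w,S}$ is $2R\sqrt q$-Lipschitz. By~\eqref{eq:conc}, a random $O$ violates any given inequality with probability $e^{-\Omega(q^2)}$. There are only $2^{O(q)}$ pairs $(w,S)$, so the set of valid $O$ is nonempty. It is also open, and rational matrices are dense in $SO(m)$ by the Cayley transform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We first fix constants that depend only on $\epsilon$. Choose $\beta>0$ with
\[
4\beta+\ln(1+\beta)+\ln(1/e+2\beta)\le-1+\epsilon ,
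\]
and take $b,\Delta$ from Lemma~\ref{lm:cover}. Choose a polynomial $\phi(x)=\sum_{r=0}^R\phi_rx^r$ within $\beta$ of $\ln(\beta^2+x)$ on $[0,\Delta]$. Let $\chi=(b\Delta+1)^R$, and choose $\zeta>0$ with $\zeta\sum_r|\phi_r|(b\Delta)^r\le\beta$. Finally take $q$ and $O$ from Lemma~\ref{lm:gadget}, with $q$ so large that $2\Delta\ln(bq+1)\le\beta q$. Since $h\le\Delta N$, this ensures $(m+1)^{2h}\le e^{\beta d}$.

Given a set system from Lemma~\ref{lm:cover}, greedily color the sets with $\chi$ colors so that distinct sets within distance $R$ in the intersection graph get different colors. For each $g$, identify $T_g$ with $[b]$, and output the $m$ columns of $O_c$ as vectors in $E_g$, where $c$ is the color of $T_g$. This produces rational unit vectors in deterministic polynomial time.

In the {\sc Yes} case, the vectors belonging to a partition form an orthonormal basis. In particular, if the output does not span $\Q^d$ we can answer {\sc No} directly, so we may assume that it does.

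In the {\sc No} case, select any $d$ of the vectors. Let $s_g$ be the number selected from $T_g$, and let $P_g$ be the projection onto their span. The squared determinant of the selection is $\det X$, where $X=\sum_gP_g$. Let $\tilde X=\sum_g\tilde P_g$ be as in Lemma~\ref{lm:random}. Both matrices have spectrum in $[0,\Delta]$. Writing $P_g[p,p']$ for the $q\times q$ blocks, we have for $1\le r\le R$
\[
\tr X^r=\sum\tr\bigl(P_{g_1}[p_0,p_1]\,P_{g_2}[p_1,p_2]\cdots P_{g_r}[p_{r-1},p_r]\bigr).
\]
The sum is over the at most $N(b\Delta)^r$ sequences with $p_r=p_0$ and $p_{i-1},p_i\in T_{g_i}$.

Distinct sets in one such sequence have distinct colors. So its term has the form $\tau_{w,S}(O)$, and the corresponding term for $\tilde X$ has mean $\E\,\tau_{w,S}(\tilde O)$. Lemma~\ref{lm:gadget} and the choice of $\zeta$ give $\tr\phi(X)\le\E\tr\phi(\tilde X)+\beta d$. Therefore
\[
\ln\det X\le\tr\phi(X)+\beta d\le\E\ln\det(\beta^2I+\tilde X)+3\beta d
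\le\ln\E\det(\beta^2I+\tilde X)+3\beta d .
\]
By Lemma~\ref{lm:random} and the choice of $\beta$, the right side is at most $-(1-\epsilon)d$.

The claim for $j$-MSD follows by taking the Gram matrix. The claim for $j$-MVS follows from Section~\ref{sec:simplex}, since $d+1=e^{o(d)}$.
\end{proof}

\section{The Integrality Gap}\label{sec:gap}

Random vectors, which are known to show sharpness at the exponential scale~\cite{Zha}, also show that the gain in Theorem~\ref{thm:full} is nearly the best possible.

\begin{theorem}\label{thm:gap}
For all large $d$ there are unit vectors $v_1,\ldots,v_n$ spanning $\R^d$ such that
\[
\max_{|S|=d}\det(V_S)^2\le e^{O(\sqrt d\log d)}\;d!\,\det\Bigl(\frac1n\sum_iv_iv_i^T\Bigr).
\]
\end{theorem}
\begin{proof}
Take $n=d^3$ independent uniform unit vectors, and let $Y=\frac dn\sum v_iv_i^T$. Then $\tr Y=d$ and $\E\|Y-I\|_F^2\le1/d$. With probability at least $1-4/d$ we have $\|Y-I\|_F\le\frac12$, and hence $\det Y\ge e^{-1/4}$.

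The squared determinant of a standard Gaussian $d\times d$ matrix is a product of independent chi-squared variables with $1,\ldots,d$ degrees of freedom. The lengths of its columns are independent of their directions, and have $2p$-th moments at least $d^p$. So for every positive integer $p$ and every $S$ of size $d$,
\[
\E\det(V_S)^{2p}\le d^{-dp}\prod_{k=0}^{p-1}\prod_{i=1}^d(i+2k)
=\Bigl(\frac{d!}{d^d}\Bigr)^p\,\prod_{k=0}^{p-1}\binom{d+2k}{2k}
\le\Bigl(\frac{d!}{d^d}\Bigr)^p(d+1)^{p^2}.
\]
By Markov's inequality and a union bound, with probability at least $\frac12$ every $S$ satisfies $\det(V_S)^2\le\frac{d!}{d^d}(d+1)^p(2n^d)^{1/p}$. Take $p=\lceil\sqrt d\rceil$.
\end{proof}

The $D$-optimal design relaxation of $d$-MSD maximizes $\det(\sum c_iv_iv_i^T)$ over $c\ge0$ with $\sum c_i=d$. By Theorems~\ref{thm:full} and~\ref{thm:gap}, its worst-case ratio to the optimum is $\exp(d-d^{1/2+o(1)})$.

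\section{Conclusion}

Unless $\mathsf P=\NP$, the optimal base of the approximation ratio is $e$ for $j$-MSD and $\sqrt e$ for $j$-MVS. Within that limit, we have improved the ratio for $j$-MSD by a factor of $\exp(j^{1/2-\epsilon})$, which is nearly all that the convex relaxation allows.

We do not know whether ratio $\exp(j-j^\alpha)$ can be achieved for some $\alpha>1/2$. By Theorem~\ref{thm:gap}, this would require a stronger upper bound on the optimum. It is also open whether the gain in Theorem~\ref{thm:sign} can be raised to $\exp(\Omega(\sqrt m))$.

\end{document}
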